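\documentclass[11pt]{article}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{ques}[thm]{Question}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Str}{Str}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Or}{O}
\DeclareMathOperator{\Her}{H}
\newcommand{\Ff}{\mathrm{F}_4}
\newcommand{\Pl}{\mathbb{P}^1}
\newcommand{\tp}{\mathsf{T}}

\title{\textsc{$R$-triviality of groups of type $\Ff$}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that, over any field of characteristic different from $2$ and $3$, every simple algebraic group of type $\Ff$ is $R$-trivial, and therefore retract rational. The main step is to show that two isotopic Albert algebras with isometric trace forms are isomorphic. This extends to all Albert algebras the theorems of Thakur and of Alsaody, Chernousov and Pianzola on first Tits constructions.
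\end{abstract}

\section{Introduction}

The variety underlying a connected reductive group $G$ over a field $k$ is always unirational, but it need not be rational. The standard way to measure the difference is Manin's $R$-equivalence, which identifies points of $G(k)$ joined by a rational curve. One says that $G$ is $R$-trivial if $G(K)$ consists of a single class for every field extension $K/k$. This property is necessary for retract rationality and, for isotropic simply connected groups, it amounts to a positive answer to the Kneser--Tits problem over all extensions of $k$ \cite{G2}.

For classical groups, much is known, and $R$-triviality often fails (see, for example, \cite{M} and \cite{G2}). Anisotropic exceptional groups are harder to approach. Groups of type $\mathrm{G}_2$ are rational, so the first case to consider is that of groups of type $\Ff$. These are exactly the automorphism groups of Albert algebras, that is, of the $27$-dimensional exceptional Jordan algebras. We are thus led to the following problem.

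\begin{ques}\label{ques}
\normalfont
Let $A$ be an Albert algebra over $k$. Is the group $\Aut(A)$ $R$-trivial?
\end{ques}

The answer has long been known to be positive when $A$ is reduced (see \cite{CP} and \cite{ACP1}), so the question is about division algebras. These are all obtained from one of two constructions due to Tits. For the first construction, $R$-triviality was proved by Thakur \cite{T2} and by Alsaody, Chernousov and Pianzola \cite{ACP1}. Thakur also showed in \cite{T3} that every Albert algebra has at least one isotope whose automorphism group is $R$-trivial. To our knowledge, the general case has remained open. By contrast, the structure group $\Str(A)$, a reductive group of type $\mathrm{E}_6$ containing $\Aut(A)$, is always $R$-trivial, by the solution of the Tits--Weiss conjecture in \cite{ACP2} and \cite{T4}.

In this paper, we answer Question \ref{ques} for all Albert algebras, away from characteristics $2$ and $3$.

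\begin{thm}[Theorem \ref{main}]
Let $k$ be a field of characteristic different from $2$ and $3$. Every simple algebraic group of type $\Ff$ over $k$ is $R$-trivial and retract rational.
\end{thm}

The quotient of $\Str(A)$ by $\Aut(A)$ is the variety of invertible elements $u \in A$, and the fibers of the quotient map are the torsors attached to the isotopes $A^{(u)}$. For a first Tits construction, all isotopes are isomorphic \cite{PR1}, so these torsors are trivial. In general they are not, because the quadratic trace form $q_A$ can change under isotopy. We show that this is the only obstruction.

\begin{thm}[Theorem \ref{isotopy}]
Let $A$ be an Albert algebra over a field of characteristic different from $2$ and $3$, and let $u \in A$ be invertible. Then $A^{(u)} \cong A$ if and only if $q_{A^{(u)}} \cong q_A$.
\end{thm}

To prove this, we join $A$ to $A^{(u)}$ by a one-parameter family of isotopes with constant trace form. Such a family has good reduction everywhere on $\Pl$, which forces it to be constant, in the spirit of \cite{RR} and \cite{G1}. The family itself comes from an auxiliary reduced Albert algebra $B$, once we show that the variety of embeddings of a cubic field in $B$ is rational as soon as it has a point. The analogous variety for symmetric $3 \times 3$ matrices is birational to a Fano threefold whose rationality was established by Kuznetsov and Prokhorov \cite{KP}. Our argument is a direct one and does not use their result.

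Finally, we recall that Serre and Rost asked whether Albert algebras are classified by their cohomological invariants $f_3$, $f_5$ and $g_3$ \cite{Se}. Parimala, Sridharan and Thakur \cite{PST} proved this for second Tits constructions built on the same algebra with involution, and Thakur \cite{T1} obtained a classification up to isotopy when the involution is allowed to vary. Theorem \ref{isotopy} gives a positive answer within each isotopy class. We do not address the remaining part of that question, namely whether $f_3$ and $g_3$ determine the isotopy class.

\section{Preliminaries}

We collect here the definitions and the known results on which the proofs rely.

All fields have characteristic different from $2$ and $3$. Over a finite field, a group of type $\Ff$ is split, hence rational and $R$-trivial. We therefore assume that the base field $k$ is infinite. Then $G(K)$ is Zariski dense in $G_K$ for every connected reductive $k$-group $G$ and every field extension $K/k$.

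\begin{dfn}
\normalfont
A connected algebraic group $G$ over $k$ is $R$-trivial if, for every field extension $K/k$ and every $g \in G(K)$, there is a rational map $f:\mathbb{A}^1_K \dashrightarrow G_K$, defined at $0$ and $1$, with $f(0)=1$ and $f(1)=g$. An integral $k$-variety is retract rational if the identity map of some dense open subset factors through an open subset of an affine space.
\end{dfn}

Our references for Albert algebras are \cite{J}, \cite[Chapter IX]{KMRT} and \cite[Chapter 5]{SV}. An Albert algebra $A$ has a linear trace $T$, a cubic norm $N$ and a quadratic adjoint map $x \mapsto x^{\#}$. We set
$$T(x,y)=T(xy), \qquad q_A(x)=\tfrac12 T(x,x), \qquad x \times y=(x+y)^{\#}-x^{\#}-y^{\#}.$$
The quadratic form $q_A$ is non-degenerate, and we call it the trace form of $A$. We will use the standard identity
\begin{equation}\label{adj}
(x \times y)^{\#}+x^{\#} \times y^{\#}=T(x^{\#},y)\,y+T(x,y^{\#})\,x.
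\end{equation}

The primitive idempotents of $A$ are the elements $c$ with $T(c)=1$ and $c^{\#}=0$. The algebra $A$ is reduced if it contains one, which happens exactly when $N$ is isotropic. Otherwise, $A$ is a division algebra, and every element outside $k$ generates a cubic subfield. For a primitive idempotent $c$, we denote by $A_0(c)$ and $A_{1/2}(c)$ the eigenspaces of multiplication by $c$ for the eigenvalues $0$ and $1/2$. They have dimensions $10$ and $16$.

A frame is a triple $(e_1,e_2,e_3)$ of pairwise orthogonal primitive idempotents. It determines a Peirce decomposition, orthogonal for $q_A$,
$$A=ke_1 \oplus ke_2 \oplus ke_3 \oplus V_1 \oplus V_2 \oplus V_3,$$
where $V_i=A_{1/2}(e_{i+1}) \cap A_{1/2}(e_{i+2})$ and indices are read modulo $3$. By Jacobson's coordinatization theorem, $A$ is then isomorphic to an algebra $\Her_3(C,\Gamma)$ of twisted hermitian matrices over an octonion algebra $C$, in such a way that the $e_i$ become the diagonal matrix units. If $n_C$ is the norm form of $C$, then
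\begin{equation}\label{peirce}
q_A|_{V_i} \cong \langle \gamma_i \rangle \otimes n_C \quad \text{for some } \gamma_i \in k^{\times} \text{ with } \gamma_1\gamma_2\gamma_3=1.
\end{equation}
Over an algebraically closed field, $\Aut(A)$ acts transitively on primitive idempotents and on frames. The stabilizer of a frame is $\mathrm{Spin}_8$, so frames form an irreducible variety of dimension $52-28=24$.

\begin{rem}\label{matrix}
\normalfont
The following facts can be checked over an algebraic closure, where they are read off from the usual formula for the adjugate of a $3 \times 3$ matrix.
\begin{enumerate}
\item If $c$ is a primitive idempotent, then $c \times A=A_0(c)$. For $y \in A_0(c)$ we have $y^{\#}=T(y^{\#})c$, and the quadratic form $y \mapsto T(y^{\#})$ is non-degenerate on $A_0(c)$. The primitive idempotents in $A_0(c)$ form a smooth affine quadric of dimension $8$.
\item If $v \in A_{1/2}(c)$ and $q_A(v) \neq 0$, then $-v^{\#}/q_A(v)$ is a primitive idempotent in $A_0(c)$. In particular, every primitive idempotent belongs to a frame defined over the same field.
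\item If $v=v_1+v_2+v_3$ with $v_i \in V_i$, then the component of $v^{\#}$ in $\bigoplus_i ke_i$ is $-\sum_i q_A(v_i)e_i$.
\end{enumerate}
\end{rem}

Next, we recall the notion of isotopy. For $u \in A$, put $U_u(x)=2u(ux)-u^2x$.

\begin{dfn}
\normalfont
Let $u \in A$ be invertible. The isotope $A^{(u)}$ is the vector space $A$ with the product $(xu)y+x(uy)-(xy)u$. It is an Albert algebra with unit $u^{-1}$, norm $N(u)N$ and bilinear trace $T(U_ux,y)$.
\end{dfn}

For $\lambda \in k^{\times}$, multiplication by $\lambda$ is an isomorphism $A^{(\lambda u)} \cong A^{(u)}$. The structure group $\Str(A)$ is the group of similarities of $N$. It is connected and reductive, and the isomorphisms $A^{(u)} \rightarrow A$ are exactly the elements $g \in \Str(A)$ such that $g(u^{-1})=1$.

We need the following classical results. The first is due to Serre and Rost, and to Petersson and Racine \cite{Se}, \cite{PR2}. For the second, it is enough to treat reduced algebras, since every Albert algebra becomes reduced over an extension of degree $1$ or $3$, and this case is \cite[Theorem 5.5.1]{SV}. The third is Springer's classification \cite[Theorem 5.8.1]{SV}.

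\begin{thm}\label{known}
Let $A$ be an Albert algebra over $k$.
\begin{enumerate}
\item There is a unique $3$-fold Pfister form $\pi_A$ over $k$ such that, whenever $A_K \cong \Her_3(C,\Gamma)$ for a field extension $K/k$, we have $n_C \cong (\pi_A)_K$.
\item For every invertible $u \in A$, we have $\pi_{A^{(u)}} \cong \pi_A$.
\item If $A$ and $B$ are reduced, $\pi_A \cong \pi_B$ and $q_A \cong q_B$, then $A \cong B$.
\end{enumerate}
\end{thm}

The last ingredient is the theorem of Alsaody, Chernousov and Pianzola \cite{ACP2}, and of Thakur \cite{T4}.

\begin{thm}\label{tw}
For every Albert algebra $A$, the group $\Str(A)$ is $R$-trivial.
\end{thm}

\section{Main results}

We start by explaining how the trace form of an Albert algebra can be recovered from a cubic subalgebra. This will let us move information between a division algebra and a reduced one.

Let $E$ be a cubic \'etale $k$-algebra, with norm $N$. For $y \in E^{\times}$, put $y^{\#}=N(y)y^{-1}$, so that
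$$N(y^{\#})=N(y)^2 \qquad \text{and} \qquad (y^{\#})^{\#}=N(y)y.$$
Note that, if $N(y)$ is a square, then $y^{\#} \equiv y$ modulo $E^{\times 2}$.

Let $\iota:E \rightarrow A$ be an embedding, that is, an injective unital homomorphism. Over a field $L$ splitting $E$, the primitive idempotents of $E_L$ are sent to a frame of $A_L$, and $\iota(E)^{\perp} \otimes L=V_1 \oplus V_2 \oplus V_3$. We write $(d_1,d_2,d_3) \in L^3$ for the corresponding coordinates of an element $d \in E$. Define a quadratic map
$$Q_{\iota}:\iota(E)^{\perp} \rightarrow E$$
by letting $\iota(Q_{\iota}(v))$ be the orthogonal projection of $-v^{\#}$ on $\iota(E)$. By Remark \ref{matrix}(3), the coordinates of $Q_{\iota}(v_1+v_2+v_3)$ are the scalars $q_A(v_i)$. Since $k$ is infinite, there are vectors $v$ such that $Q_{\iota}(v)$ is invertible.

\begin{dfn}
\normalfont
An element $d \in E^{\times}$ is a parameter of the pair $(A,\iota)$ if, over every field $L$ splitting $E$, we have $q_A|_{V_i} \cong \langle d_i \rangle \otimes (\pi_A)_L$ for $i=1,2,3$.
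\end{dfn}

A parameter remains one after extending scalars or multiplying it by a square. For $y \in E^{\times}$, we write $A^{(y)}$ for the isotope $A^{(\iota(y))}$. It comes with the embedding $\iota^{(y)}:e \mapsto \iota(ey^{-1})$.

The first lemma produces parameters and describes their behavior under isotopy.

\begin{lem}\label{param}
Let $\iota:E \rightarrow A$ be an embedding.
\begin{enumerate}
\item If $Q_{\iota}(v)$ is invertible, then $Q_{\iota}(v)^{\#}$ is a parameter of $(A,\iota)$. In particular, there is a parameter whose norm is a square.
\item For $y \in E^{\times}$, the embeddings $\iota$ and $\iota^{(y)}$ have the same orthogonal complement, and $Q_{\iota^{(y)}}=y^{\#}Q_{\iota}$. If $d$ is a parameter of $(A,\iota)$, then $y^{\#}d$ is a parameter of $(A^{(y)},\iota^{(y)})$.
\end{enumerate}
\end{lem}

\begin{proof}
We work over a field splitting $E$. The $i$-th coordinate of $Q_{\iota}(v)^{\#}$ is $q_A(v_{i+1})q_A(v_{i+2})$. By \eqref{peirce}, this is the product of $\gamma_{i+1}\gamma_{i+2}=\gamma_i^{-1}$ and two non-zero values of $\pi_A$. Non-zero values of a Pfister form are similarity factors, which proves (1).

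The operator $U_{\iota(y)}$ preserves $\iota(E)$ and acts on $V_i$ as the scalar $y_{i+1}y_{i+2}=(y^{\#})_i$. The frame $(y_i^{-1}e_i)_i$ of $A^{(y)}$ has the same Peirce spaces $V_i$ as the frame $(e_i)_i$ of $A$. Hence, the trace form of $A^{(y)}$ restricts to $(y^{\#})_i\, q_A$ on $V_i$. Together with Theorem \ref{known}(2), this gives (2).
\end{proof}

The next lemma shows that a parameter carries all the information that we need.

\begin{lem}\label{trace}
Let $\iota:E \rightarrow A$ and $j:E \rightarrow B$ be embeddings in Albert algebras with $\pi_A \cong \pi_B$. If $(A,\iota)$ and $(B,j)$ have a common parameter, then $q_A \cong q_B$.
\end{lem}

\begin{proof}
Let $d$ be the common parameter and put $\pi=\pi_A$. We have to show that $q_A$ is determined by $E$, $\pi$ and $d$. By Springer's theorem on extensions of odd degree, we may assume that $E=k \times \Delta$, with $\Delta$ quadratic \'etale. If $\Delta$ is split, the claim follows from the definition of a parameter. So, suppose that $\Delta$ is a field, and let $c=\iota(1,0)$.

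The field $\Delta$ splits $E$, and $A_{1/2}(c) \otimes \Delta=V_2 \oplus V_3$, where the two summands are orthogonal and are exchanged by the conjugation of $\Delta/k$. Therefore, $w \mapsto w+\overline{w}$ identifies $V_2$ with $A_{1/2}(c)$, and
$$q_A|_{A_{1/2}(c)} \cong \Tr_{\Delta/k}(\langle d_2 \rangle \otimes \pi_{\Delta}).$$

On the other hand, $c$ belongs to a frame of $A$ defined over $k$, by Remark \ref{matrix}(2). Applying \eqref{peirce} to this frame, we get
$$q_A \cong \langle \tfrac12,\tfrac12,\tfrac12 \rangle \perp \langle \gamma_1,\gamma_2,\gamma_3 \rangle \otimes \pi \qquad \text{and} \qquad q_A|_{A_{1/2}(c)} \cong \langle \gamma_2,\gamma_3 \rangle \otimes \pi.$$
The second form is similar to the Pfister form $\langle 1,\gamma_1 \rangle \otimes \pi$, and so determines it, as similar Pfister forms are isometric. By Witt cancellation, it also determines $\langle \gamma_1 \rangle \otimes \pi$, hence $q_A$.
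\end{proof}

We now come to the geometric part of the argument. Over an algebraic closure, a frame is a self-polar triangle in the octonion projective plane. Given one such triangle, we show that a general second one can be recovered from the three lines joining corresponding vertices. This description is symmetric in the vertices, so it is compatible with twisting by a cubic field.

\begin{prop}\label{rational}
Let $B$ be an Albert algebra over $k$, let $E/k$ be a cubic field extension and let $j_0:E \rightarrow B$ be an embedding. Then, the variety $X$ of embeddings of $E$ in $B$ is $k$-rational. Moreover, for every $j_1 \in X(k)$, there is a rational map $t \mapsto j_t$ from $\mathbb{A}^1_k$ to $X$, defined at $0$ and $1$, that takes the values $j_0$ and $j_1$ there.
\end{prop}

\begin{proof}
We regard $X$ as the orbit of $j_0$ under the algebraic group $\Aut(B)$ in the affine space $\Hom_k(E,B)$. Over $\overline{k}$, it is the variety of frames.

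Let $\varepsilon \in E \otimes E$ be the primitive idempotent corresponding to the multiplication map $E \otimes E \rightarrow E$, and put $c=j_0(\varepsilon) \in B_E$. The primitive idempotents of $B_E$ orthogonal to $c$ form a smooth affine quadric $Z$ over $E$ of dimension $8$, which has an $E$-point by Remark \ref{matrix}. So, $Z$ is $E$-rational and its Weil restriction $R_{E/k}Z$ is $k$-rational, of dimension $24$. For any primitive idempotent $x$, the element $c \times x$ is annihilated by both $c$ and $x$, by Remark \ref{matrix}(1), and has zero adjoint, by \eqref{adj}. We claim that the formula
$$\Psi(j)=\frac{c \times j(\varepsilon)}{T(c \times j(\varepsilon))}$$
defines a birational map $\Psi:X \dashrightarrow R_{E/k}Z$.

To prove the claim, we may extend scalars to $\overline{k}$. Then $j_0$ becomes a frame $(c_1,c_2,c_3)$, and $\Psi$ sends a frame $(x_1,x_2,x_3)$ to the triple of primitive idempotents
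$$z_i=\frac{c_i \times x_i}{T(c_i \times x_i)}.$$
Let $X^{\circ} \subset X$ be the open subset on which the three denominators and
$$\nu=T(z_1,z_2)T(z_2,z_3)T(z_3,z_1)$$
are non-zero. For a point of $X^{\circ}$, consider the linear map
$$M:B \rightarrow B, \qquad M(y)=z_1 \times (z_3 \times (z_2 \times y)),$$
which depends only on $(z_1,z_2,z_3)$. If $y \in B_0(z_i)$, then \eqref{adj} and Remark \ref{matrix}(1) give
$$(z_{i+1} \times y)^{\#}=T(z_{i+1},y^{\#})\,z_{i+1}=T(z_i,z_{i+1})\,T(y^{\#})\,z_{i+1}.$$
Hence, $y \mapsto z_{i+1} \times y$ is a similitude $B_0(z_i) \rightarrow B_0(z_{i+1})$ for the forms $T(y^{\#})$, and $M$ restricts to a similitude of $B_0(z_1)$ with multiplier $\nu$.

Both $x_i$ and $z_{i+1}$ lie in $B_0(x_{i+1})$, so $z_{i+1} \times x_i$ is a multiple of $x_{i+1}$, again by Remark \ref{matrix}(1). It is non-zero because $x_i \in B_0(z_i)$. The same holds for the $c_i$. Thus,
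$$M(x_1)=\lambda x_1 \qquad \text{and} \qquad M(c_1)=\mu c_1$$
for some non-zero scalars $\lambda$ and $\mu$. The polar form of $T(y^{\#})$ takes the non-zero value $T(c_1 \times x_1)$ on these two eigenvectors, so $\lambda\mu=\nu$. In particular, $\lambda=\nu/T(M(c_1))$ is a rational function of $(z_1,z_2,z_3)$.

Suppose for the moment that, at some point of $X^{\circ}$, the kernel of $M-\lambda$ has dimension $1$. Then, the same holds on a dense open subset of $X^{\circ}$, and Cramer's rule expresses this kernel rationally in terms of $(z_1,z_2,z_3)$. We recover $x_1$ as its unique element of trace $1$, and then $x_2$ and $x_3$ by normalizing $z_2 \times x_1$ and $z_3 \times x_2$. So, $\Psi$ is birational onto the closure of its image. Since source and target are irreducible of dimension $24$, the claim follows.

It remains to exhibit such a point. As $\Aut(B)$ is transitive on frames, we are free to choose both $(c_i)_i$ and $(x_i)_i$. Write $B$ as the algebra of hermitian $3 \times 3$ matrices over the octonions $C$, so that
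$$B=\mathrm{Sym}^2(\overline{k}^{\,3}) \oplus \big(\Lambda^2(\overline{k}^{\,3}) \otimes C^0\big),$$
where $C^0$ is the space of octonions of trace zero. For $f \in \overline{k}^{\,3}$, let $[f]$ be the matrix of the vector product $f \wedge -$. Linearizing the adjugate formula gives
\begin{equation}\label{cross}
(ff^{\tp}) \times y=[f]\,y^{\tp}\,[f]^{\tp} \qquad \text{for all } y \in B,
\end{equation}
where $\tp$ denotes the transpose without conjugation. No product of two octonions occurs here, so the computation is the same as for ordinary matrices.

Let $\epsilon_1,\epsilon_2,\epsilon_3$ be the standard basis of $\overline{k}^{\,3}$. For a general $w \in \overline{k}$, put
$$a_0=\frac{w^2-1}{w^2+3}, \qquad a_1=\frac{2(1-w)}{w^2+3}, \qquad a_2=\frac{2(1+w)}{w^2+3}.$$
Then, $a_1a_2 \neq 0$, $a_1^2+a_2^2 \neq 0$ and $a_1^3 \neq \pm a_2^3$. Moreover, $a_0+a_1+a_2=1$ and $a_0a_1+a_1a_2+a_2a_0=0$, so the vectors $g_i=a_0\epsilon_i+a_1\epsilon_{i+1}+a_2\epsilon_{i+2}$ form an orthonormal basis. Take $x_i=\epsilon_i\epsilon_i^{\tp}$ and $c_i=g_ig_i^{\tp}$. By \eqref{cross}, we have $c_i \times x_i=f_if_i^{\tp}$, where
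$$f_i=\epsilon_i \wedge g_i=a_1\epsilon_{i+2}-a_2\epsilon_{i+1}.$$
Since $f_i \cdot f_i=a_1^2+a_2^2$ and $f_i \cdot f_{i+1}=-a_1a_2$, this point lies in $X^{\circ}$. Up to a non-zero scalar, $M$ is the map $y \mapsto Dy^{\tp}D^{\tp}$, with $D=[f_1][f_3][f_2]$. From
$$f_{i+1} \wedge \epsilon_i=-a_2\epsilon_{i+1} \qquad \text{and} \qquad f_{i+1} \wedge g_i=a_1g_{i+1},$$
we see that the singular matrix $D$ has eigenvalues $\alpha=-a_2^3$ on $\epsilon_1$, $\beta=a_1^3$ on $g_1$, and $0$. Therefore, the non-zero eigenvalues of $y \mapsto Dy^{\tp}D^{\tp}$ are $\alpha^2$, $\alpha\beta$ and $\beta^2$ on the first summand of $B$, and $-\alpha\beta$ on the second. As $\alpha \neq \pm\beta$, the eigenvalue $\alpha^2$ of $x_1$ is simple. This proves the claim, and so $X$ is $k$-rational.

For the last assertion, let $U \subset X$ be a dense open subset isomorphic to an open subset of $\mathbb{A}^{24}_k$. Since $X$ is homogeneous and $\Aut(B)(k)$ is dense, there is $g \in \Aut(B)(k)$ such that $gj_0$ and $gj_1$ both lie in $U$. We join them by a line and translate back by $g^{-1}$.
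\end{proof}

Using parameters, we can turn a curve of embeddings in a reduced algebra into a curve of isotopes of a division algebra.

\begin{prop}\label{curve}
Let $A$ be an Albert algebra over $k$ with a cubic subfield $\iota:E \rightarrow A$, and let $u \in E^{\times}$ be such that $q_{A^{(u)}} \cong q_A$. Then, there is $y \in E(t)^{\times}$, regular at $0$ and $1$, such that $y(0)=1$, $y(1)=N(u)u$, and the trace form of $A_{k(t)}^{(y)}$ is isometric to $(q_A)_{k(t)}$.
\end{prop}

\begin{proof}
Let $C$ be the octonion algebra with norm form $\pi_A$. The regular representation of $E$ consists of operators that are self-adjoint for the bilinear form $\Tr_{E/k}(xy)$. Diagonalizing this form, we get an embedding of $E$ in an algebra $\Her_3(k,\Gamma)$, hence in the reduced Albert algebra $B'=\Her_3(C,\Gamma)$.

By Lemma \ref{param}(1), we can choose a parameter $d$ for $A$ and a parameter $d'$ for $B'$, both with square norm. Put $B=B'^{\,(d/d')}$, and let $j_0:E \rightarrow B$ be its natural embedding. Then, $B$ is reduced and $\pi_B \cong \pi_A$. By Lemma \ref{param}(2), the pair $(B,j_0)$ has the parameter $(d/d')^{\#}d'$, which equals $d$ up to a square. Lemmas \ref{param}(2) and \ref{trace} now give
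\begin{equation}\label{same}
q_{A_K^{(z)}} \cong q_{B_K^{(z)}} \qquad \text{for every field extension } K/k \text{ and every } z \in E_K^{\times}.
\end{equation}

Taking $z=u$ and $z=1$, we obtain $q_{B^{(u)}} \cong q_B$. So, by Theorem \ref{known}, there is an isomorphism $\varphi:B^{(u)} \rightarrow B$. Put $j_1=\varphi \circ j_0^{(u)}$. Choose $v_0 \in j_0(E)^{\perp}$ with $Q_{j_0}(v_0)$ invertible, and put $v_1=\varphi(v_0)$. By Lemma \ref{param}(2), we have $v_1 \in j_1(E)^{\perp}$ and
$$Q_{j_1}(v_1)=u^{\#}Q_{j_0}(v_0).$$

Let $j_t$ be a curve of embeddings from $j_0$ to $j_1$, as in Proposition \ref{rational}, and let $v_t$ be the orthogonal projection of $(1-t)v_0+tv_1$ on $j_t(E)^{\perp}$. The element
$$\delta(t)=Q_{j_t}(v_t)^{\#} \in E(t)$$
is regular and non-zero at $0$ and $1$. Define $y=\delta(t)/\delta(0)$. Then, $y(0)=1$ and $y(1)=(u^{\#})^{\#}=N(u)u$.

By Lemma \ref{param}, the pair $(B_{k(t)},j_t)$ has the parameter $\delta(t)$, and the pair $(B_{k(t)}^{(y)},j_0^{(y)})$ has the parameter $y^{\#}\delta(0)$. Since $N(y)$ is a square, these two elements agree up to a square. Hence, by Lemma \ref{trace}, the algebras $B_{k(t)}^{(y)}$ and $B_{k(t)}$ have isometric trace forms. We conclude by applying \eqref{same} with $z=y$ and $z=1$.
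\end{proof}

The following proposition shows that the isomorphism class does not vary along such a curve. Its last step is a special case of the constancy of torsors on the projective line (see \cite{RR} and \cite{G1}), for which we include a direct argument.

\begin{prop}\label{constant}
Let $A$ be an Albert division algebra over $k$ with a cubic subfield $E$. Let $y \in E(t)^{\times}$ be regular and non-zero at $0$ and $1$, and assume that the trace form of $A_{k(t)}^{(y)}$ is isometric to $(q_A)_{k(t)}$. Then, $A^{(y(0))} \cong A^{(y(1))}$.
\end{prop}

\begin{proof}
Let $U \subset \Pl_k$ be the open subset on which $y$ is regular and invertible. We first extend the Albert algebra $(A \otimes \mathcal{O}_U)^{(y)}$ over $U$ to an Albert algebra over $\Pl_k$.

Let $s$ be a closed point outside $U$. Denote by $R$ the completed local ring at $s$, by $\varpi$ a uniformizer, by $K$ the fraction field and by $\kappa$ the residue field. We claim that $A_K^{(y)}$ comes from an Albert algebra over $R$.

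If $E \otimes \kappa$ is a field, then $E \otimes R$ is a discrete valuation ring with uniformizer $\varpi$. So, $y=\varpi^n y'$ for some unit $y'$ of $E \otimes R$, and $A_K^{(y)} \cong A_K^{(y')}$ comes from $(A \otimes R)^{(y')}$.

If $E \otimes \kappa$ is not a field, then neither is $E \otimes K$, by Hensel's lemma. Hence, the norm of $A_K$ is isotropic, and both $A_K$ and $A_K^{(y)}$ are reduced. They have isometric trace forms by hypothesis, so they are isomorphic by Theorem \ref{known}. Thus, $A_K^{(y)}$ comes from $A \otimes R$, and the claim holds in both cases.

Gluing these finitely many local lattices to the given sheaf on $U$, we get a locally free sheaf of algebras $\mathcal{A}$ on $\Pl_k$, whose bilinear trace is everywhere non-degenerate and whose norm takes values in $\mathcal{O}_{\Pl}$. Its fibers at $0$ and $1$ are $A^{(y(0))}$ and $A^{(y(1))}$.

As a vector bundle, $\mathcal{A} \cong \bigoplus_i \mathcal{O}(n_i)$, and $\sum_i n_i=0$ since $\mathcal{A}$ is self-dual. If some $n_i$ were positive, there would be a global section $a$ with $a(0) \neq 0$ and $a(\infty)=0$. Its norm is a global function on $\Pl_k$ that vanishes at $\infty$, so it is zero. Then, $a(0)$ would be a non-zero element of norm zero in the division algebra $A^{(y(0))}$, which is impossible. So, all the $n_i$ are zero. It follows that evaluation at any rational point is an isomorphism from the $k$-algebra $H^0(\Pl_k,\mathcal{A})$ to the fiber at that point. In particular, the fibers at $0$ and $1$ are isomorphic.
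\end{proof}

Putting the last two propositions together, we get the classification of isotopes.

\begin{thm}\label{isotopy}
Let $A$ be an Albert algebra over a field of characteristic different from $2$ and $3$, and let $u \in A$ be invertible. Then $A^{(u)} \cong A$ if and only if $q_{A^{(u)}} \cong q_A$.
\end{thm}

\begin{proof}
The condition is clearly necessary, so assume that $q_{A^{(u)}} \cong q_A$. If $A$ is reduced, which is always the case over a finite field, then so is $A^{(u)}$, and Theorem \ref{known} applies. If $u$ is a scalar, there is nothing to prove. In the remaining case, $A$ is a division algebra and $E=k[u]$ is a cubic subfield. Propositions \ref{curve} and \ref{constant} then give $A \cong A^{(N(u)u)} \cong A^{(u)}$.
\end{proof}

Since Theorem \ref{isotopy} holds over every extension of $k$, we can apply it to the generic isotope with the same trace form as $A$.

\begin{prop}\label{birational}
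Let $A$ be an Albert algebra over $k$. There is a smooth geometrically integral $k$-variety $Y$ such that $Y \times \Aut(A)$ is birational to $\Str(A) \times \SO(q_A)$.
\end{prop}

\begin{proof}
Let $Y'$ be the variety of pairs $(u,\psi)$, where $u \in A$ is invertible and $\psi$ is an isometry from $q_{A^{(u)}}$ to $q_A$. It is an $\Or(q_A)$-torsor over an open subset of $A$, so it is smooth. Let $P' \rightarrow Y'$ be the $\Aut(A)$-torsor of triples $(u,\psi,g)$, where $g:A^{(u)} \rightarrow A$ is an isomorphism of algebras. Such a $g$ is an element of $\Str(A)$ with $u=g^{-1}(1)^{-1}$, and it is also an isometry of the trace forms. Therefore,
$$P' \rightarrow \Str(A) \times \Or(q_A), \qquad (u,\psi,g) \mapsto (g,\psi g^{-1})$$
is an isomorphism of varieties. As $\Aut(A)$ is connected, the component $P=\Str(A) \times \SO(q_A)$ is an $\Aut(A)$-torsor over a connected component $Y$ of $Y'$, and $Y$ is geometrically integral.

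Let $(u,\psi)$ be the generic point of $Y$. The algebras $A_{k(Y)}^{(u)}$ and $A_{k(Y)}$ have isometric trace forms, so they are isomorphic by Theorem \ref{isotopy}. This means that the torsor $P \rightarrow Y$ is generically trivial, and the statement follows.
\end{proof}

We now have all we need to answer Question \ref{ques}.

\begin{thm}\label{main}
Let $k$ be a field of characteristic different from $2$ and $3$. Every simple algebraic group of type $\Ff$ over $k$ is $R$-trivial and retract rational.
\end{thm}

\begin{proof}
As observed in Section 2, we may assume that $k$ is infinite. Write the group as $G=\Aut(A)$, and put $P=\Str(A) \times \SO(q_A)$. The group $\SO(q_A)$ is $R$-trivial, because its points over any field are products of an even number of reflections, and any two anisotropic vectors lie on a line. So, $P$ is $R$-trivial by Theorem \ref{tw}.

By Proposition \ref{birational}, there is an isomorphism $\theta:W \rightarrow W'$ between dense open subsets $W \subset Y \times G$ and $W' \subset P$. Since $P(k)$ is dense in $P$, there is $y_0 \in Y(k)$ such that the open subset
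$$G_0=\{h \in G \mid (y_0,h) \in W\}$$
is non-empty.

Let $K/k$ be a field extension and let $g \in G(K)$. Since $G(K)$ is dense, there is $h \in G(K)$ such that both $h$ and $hg$ lie in $G_0$. By the $R$-triviality of $P$, the points $\theta(y_0,h)$ and $\theta(y_0,hg)$ are the values at $0$ and $1$ of a rational map $\mathbb{A}^1_K \dashrightarrow P_K$. Composing it with $\theta^{-1}$, the projection to $G$ and left translation by $h^{-1}$, we get a rational map $\mathbb{A}^1_K \dashrightarrow G_K$ with values $1$ at $0$ and $g$ at $1$. Hence, $G$ is $R$-trivial.

Finally, Sawant proved that a semisimple simply connected group over an infinite field is retract rational if and only if it is $R$-trivial \cite[Theorem 1]{Sa}. Since groups of type $\Ff$ are simply connected, $G$ is retract rational.
\end{proof}

\begin{rem}
\normalfont
The trace form of an Albert algebra determines, and is determined by, the invariants $f_3$ and $f_5$ \cite{Se}, and $f_3$ is the class of $\pi_A$. Theorem \ref{isotopy} therefore says that two isotopic Albert algebras are isomorphic if and only if they have the same invariant $f_5$. In particular, isotopic Albert algebras that become isomorphic over an extension of odd degree are already isomorphic over the base field.
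\end{rem}

\end{document}
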